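\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bfE}{\mathbf E}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcI}{\mathcal I}
\newcommand{\mcB}{\mathcal B}
\newcommand{\dif}{{\mathrm d}}
\newcommand{\Ind}{{\bf 1}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\title{Quenched homogenisation for kinetic random motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an invariance principle for Markov processes of kinetic type: they are reversible up to a flip of the velocities, and their noise damps the functions that are odd under this flip. If the damping is uniform, every square integrable observable of finite asymptotic variance homogenises, from almost every starting point. If it degenerates, a bounded velocity homogenises as soon as the relaxation time has a finite first moment, and no lower moment would bound the variance. We assume no mixing, sector condition or hypocoercive estimate. We deduce quenched invariance principles in stationary ergodic media for anisotropic kinetic Brownian motion in a random heat bath, for kinetic Brownian motion on a random Riemannian metric without curvature bounds, and for Langevin dynamics in a random potential.
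\end{abstract}

\maketitle

\section{Introduction}

Let a particle travel through $\bbR^d$, $d\geq2$, at unit speed, while a heat bath of local intensity $\sigma>0$ shakes its direction:
\begin{equation}\label{eq.kbm}
\dif x_t=v_t\,\dif t,\qquad \dif v_t=\sigma(x_t)\,\Pi_{v_t^\perp}\circ\dif B_t .
\end{equation}
Here $B$ is a Brownian motion with non-degenerate covariance $\mathsf C$, and $\Pi_{v^\perp}$ is the orthogonal projection onto $v^\perp$. For constant $\sigma$ this is the kinetic Brownian motion of \cite{ABT}, in the anisotropic form of Perruchaud \cite{Per}, who proved that $x$ looks Brownian on large scales. His proof rests on the exponential mixing of the velocity. He also asks what remains of the result away from equilibrium when there is no convergence in total variation.

Both points become essential when $\sigma$ is a stationary random field. The relevant Markov process is then the velocity together with the medium seen from the particle. It is not reversible, its noise is degenerate, and it has no rate of mixing. Fixing the medium means starting it from a point, and its law then typically stays singular to equilibrium for all times. We shall see that $x$ homogenises nevertheless, in almost every medium, as soon as $\sigma^{-2}$ is integrable.

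\medskip

Only two features of the model matter. Let $(Y_t)_{t\geq0}$ be a measurable Markov process on a space $E$, with an ergodic invariant probability $\pi$. Write $\bbP_y$ for its law started at $y$, and $\bbP=\bbP_\pi$. We assume that its semigroup $(P_t)$ is strongly continuous on $L^2(\pi)$, with generator $L$, and we set $\mcE(g)=-\langle Lg,g\rangle$. Let $J$ be an involution of $E$ preserving $\pi$, which plays the role of the velocity flip. It acts on functions, and $g^\pm=\frac12(g\pm Jg)$ are the even and odd parts of $g$. We call $Y$ \emph{kinetic} if the following hold.
\begin{itemize}
\item[(H1)] \emph{Reversibility up to the flip.} $P_t^*=JP_tJ$ for all $t\geq0$.
\item[(H2)] \emph{Damping of odd functions.} There is an even function $\gamma>0$ on $E$ such that
\[
\int\gamma\,(g^-)^2\,\dif\pi\leq\mcE(g),\qquad g\in\Dom(L).
\]
\end{itemize}
In examples, (H2) is a Poincar\'e inequality in the velocity variable alone, and $1/\gamma$ is the local relaxation time. Nothing is assumed about relaxation in space.

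\begin{theorem}\label{thm.main}
Let $Y$ be kinetic, let $f\in L^2(\pi;\bbR^d)$, and set $S_t=\int_0^tf(Y_s)\dif s$. Assume one of the following.
\begin{itemize}
\item[(a)] The function $1/\gamma$ is bounded, and $\sup_{t\geq1}t^{-1}\bbE|S_t|^2<\infty$.
\item[(b)] The function $f$ is odd, $f\in L^{2p}(\pi)$ and $1/\gamma\in L^q(\pi)$, for some $p,q\in[1,\infty]$ with $\frac1p+\frac1q=1$.
\end{itemize}
Then $\Sigma=\lim_{t\to\infty}t^{-1}\bbE[S_t\otimes S_t]$ exists. For $\pi$-almost every $y$, under $\bbP_y$, the process $(T^{-1/2}S_{Tt})_{t\in[0,1]}$ converges in law in $\mathcal C([0,1],\bbR^d)$, as $T\to\infty$, to a Brownian motion with covariance $\Sigma$.
\end{theorem}

The variance condition in (a) is obviously necessary for $\Sigma$ to exist. For bounded $f$, case (b) asks only that the relaxation time be integrable. Section \ref{SubsectionExamples} shows that no lower moment suffices, and that (H2) cannot be dropped.

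In the next statement, the coefficients are stationary and ergodic under the translations of $\bbR^d$, and their realisations are smooth, with no uniform bound. The expectation over the medium is denoted by $\bfE$, and fields under $\bfE$ are evaluated at the origin.

\begin{theorem}\label{thm.media}
Let $(x_t,v_t)$ be one of the following processes.
\begin{itemize}
\item[(i)] The solution of \eqref{eq.kbm}, where $\bfE[\sigma^{-2}]<\infty$.
\item[(ii)] Isotropic kinetic Brownian motion, of constant intensity, on the unit tangent bundle of a random Riemannian metric $\mathsf g$ on $\bbR^d$, where $\bfE\big[\sqrt{\det\mathsf g}\,(1+\tr\mathsf g^{-1})\big]<\infty$.
\item[(iii)] The Langevin process with potential $U$ and positive definite friction matrix $a$,
\[
\dif x_t=v_t\dif t,\qquad\dif v_t=-\big(\nabla U(x_t)+a(x_t)v_t\big)\dif t+\sqrt{2a(x_t)}\,\dif B_t,
\]
where $B$ is standard and $\bfE\big[e^{-U}(1+\|a^{-1}\|^q)\big]<\infty$ for some $q>1$.
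\end{itemize}
Then for almost every medium and every initial condition, the process does not explode, and $(T^{-1/2}x_{Tt})_{t\in[0,1]}$ converges in law to a Brownian motion with deterministic covariance $\Sigma$.

The matrix $\Sigma$ is positive definite in case (i) if $\bfE[\sigma^2]<\infty$. It is so in cases (ii) and (iii) if the coefficients and their first derivatives are bounded and $\mathsf g$, respectively $a$, is uniformly elliptic.
\end{theorem}

The model for Theorem \ref{thm.main} is the theorem of Kipnis and Varadhan \cite{KV} on reversible processes at equilibrium. Its non-reversible extensions \cite{Toth,Var,SVY,KLO} also concern the equilibrium law, and they mostly rely on a sector condition. A kinetic generator does not satisfy that condition, since $\mcE$ vanishes on functions of the position. For Langevin dynamics in a random potential, the invariance principle at equilibrium, hence on average over the medium, is due to Papanicolaou and Varadhan \cite{PV}; see also Benabou \cite{Ben}. We know of no quenched result for the processes of Theorem \ref{thm.media} in a general ergodic medium. To our knowledge, case (a) for even observables and the first moment condition in case (b) are new even at equilibrium.

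Started from a point, the standard general result is that of Cuny and Merlev\`ede \cite{CM}, under the condition of Maxwell and Woodroofe \cite{MW}. This condition amounts to the summability of $2^{-m}\|u_m\|$, where $u_m=(4^{-m}-L)^{-1}f$, and it is a quantitative assumption that ergodicity does not provide. When $J$ is the identity, (H2) is void and case (a) reduces to the reversible setting. There the passage to almost every starting point is the question of \cite[Remark 1.7]{KV}, studied in \cite{DL,CP} under stronger spectral assumptions. Our subject is the kinetic case, in which the spectral theorem is not available.

\medskip

The proof has two parts. We first show that (H1) and (H2) make $2^{-m}\|u_m\|$ \emph{square} summable. The idea of splitting the resolvent equation by parity is borrowed from \cite{Ben,BO}. We then show, without any form of reversibility, that square summability is enough once $S$ is written with forward and backward martingales, in the manner of Lyons and Zheng \cite{LZ}. A backward martingale loses its martingale property when the starting point is fixed, and this is the main difficulty. However, in the identities we use, $u_m$ only appears as a coefficient in front of a backward increment that does not depend on $m$. After a truncation its contribution is quadratic, and so the Borel--Cantelli lemma applies. The control of the excursions of $u_m$ was suggested by the capacitary inequalities of Maz'ya and Hansson \cite{Han}.

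Section \ref{SectionResolvent} contains the resolvent estimates and the martingale decompositions. The two theorems are proved in Section \ref{SectionProof}. Section \ref{SectionFurther} states what the argument gives for general Markov chains, and ends with examples.

\section{Resolvent properties of kinetic processes}\label{SectionResolvent}

We write $\|\cdot\|$ for the norm of $L^2(\pi)$ or $L^2(\bbP)$, and $R_\lambda=(\lambda-L)^{-1}$. Replacing $\gamma$ by $\gamma\wedge1$, we assume that $\gamma\leq1$, and we set
\[
\|h\|_*^2:=\int h^2\gamma^{-1}\dif\pi\geq\|h\|^2 .
\]
By (H2), $|\langle h,g\rangle|\leq\|h\|_*\,\mcE(g)^{1/2}$ for odd $h$ and $g\in\Dom(L)$.

We shall approximate $S$ by a martingale, and such approximations can be added. We may therefore assume that $f$ is real-valued and that $Jf=\kappa f$ with $\kappa=\pm1$. Indeed, $R_\lambda+R_\lambda^*$ commutes with $J$, so that
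\[
\langle f^+,R_\lambda f^+\rangle+\langle f^-,R_\lambda f^-\rangle=\langle f,R_\lambda f\rangle=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}\,\bbE[S_t^2]\,\dif t .
\]
In case (a) both terms on the left are thus bounded, and this is all we use of the variance assumption. For $m\geq0$, set
\[
\lambda_m:=4^{-m},\qquad u_m:=R_{\lambda_m}f,\qquad\Gamma_m:=\langle f,u_m\rangle=\lambda_m\|u_m\|^2+\mcE(u_m).
\]

\subsection{Square function estimate}

\begin{lemma}\label{lem.bounds}
The sequence $(\Gamma_m)$ is bounded, the function $F:=\sup_m\lambda_m|u_m^-|$ satisfies $\|F\|_*<\infty$, and $\|\lambda_mu_m^-\|_*\to0$.
\end{lemma}

\begin{proof}
We have just seen the first claim in case (a). In case (b), $\|f\|_*$ is finite by H\"older's inequality, and $\Gamma_m\leq\|f\|_*\Gamma_m^{1/2}$. The maximal ergodic theorem \cite{Kre} gives $\|F\|_{L^{2p}}\leq C_p\|f\|_{L^{2p}}$, where we take $p=1$ and $q=\infty$ in case (a). Hence $\|F\|_*<\infty$. Finally $\|\lambda_mu_m\|^2\leq\lambda_m\Gamma_m$ is summable, so $\lambda_mu_m^-\to0$ almost everywhere, and dominated convergence applies.
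\end{proof}

We shall use twice the following inequality for real sequences, valid for $k\leq M\leq\infty$:
\begin{equation}\label{eq.hardy}
\Big(\sum_{l=k}^M4^{-l}y_l^2\Big)^{1/2}\leq2\cdot2^{-k}|y_k|+2\Big(\sum_{l=k+1}^M4^{-l}(y_l-y_{l-1})^2\Big)^{1/2}.
\end{equation}
It follows from writing $y_l$ as a telescoping sum and convolving with the sequence $(2^{-i})_{i\geq0}$.

\begin{proposition}\label{prop.square}
We have $\sum_m\lambda_m\|u_m\|^2<\infty$, and $\mcE(u_m-u_k)\to0$ as $k,m\to\infty$.
\end{proposition}

\begin{proof}
Let $k<m$. By (H1), $R_{\lambda_m}^*f=\kappa Ju_m$, so the resolvent identity gives
\[
\Gamma_m-\Gamma_k=\kappa(\lambda_k-\lambda_m)\langle Ju_m,u_k\rangle .
\]
We also have $-L(u_m-u_k)=\lambda_ku_k-\lambda_mu_m$ and $\langle u_m,u_k\rangle=\langle Ju_m,u_k\rangle+2\langle u_m^-,u_k^-\rangle$. Therefore
\begin{equation}\label{eq.parity}
\mcE(u_m-u_k)+\lambda_m\|u_m\|^2+\lambda_k\|u_k\|^2
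=\kappa\frac{\lambda_k+\lambda_m}{\lambda_k-\lambda_m}(\Gamma_m-\Gamma_k)+2(\lambda_k+\lambda_m)\langle u_m^-,u_k^-\rangle .
\end{equation}
Let $a_m$ be the left-hand side for $k=m-1$. The first term on the right is then $\frac53\kappa(\Gamma_m-\Gamma_{m-1})$, which telescopes, so
\begin{equation}\label{eq.telescope}
\sum_{m=1}^Ma_m\leq\frac53|\Gamma_M-\Gamma_0|+\frac{25}4\sum_{m=0}^M\lambda_m\|u_m^-\|^2 .
\end{equation}

We bound the last sum pointwise. At a given point, let $j\geq0$ satisfy $4^{-j-1}<\gamma\leq4^{-j}$, and put $k=j+4$. Then $4^k\leq4^4/\gamma$, and $4^{-l}\leq4^{-4}\gamma$ for $l>k$. We use $|u_m^-|\leq4^mF$ for $m\leq k$, and \eqref{eq.hardy} from $k$ onwards. This gives
\[
\sum_{m=0}^M\lambda_m(u_m^-)^2\leq9\cdot4^4\,\frac{F^2}\gamma+\frac\gamma{32}\sum_{l=1}^M(u_l^--u_{l-1}^-)^2 .
\]
By (H2), the integral of the right-hand side is at most $9\cdot4^4\|F\|_*^2+\frac1{32}\sum_{l\leq M}a_l$. The second term can be absorbed in \eqref{eq.telescope}, so $\sum_ma_m<\infty$. This proves the first claim.

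Equation \eqref{eq.parity} with $k=m-1$ now shows that $\sum|\Gamma_m-\Gamma_{m-1}|<\infty$. For general $k<m$, it gives
\[
\mcE(u_m-u_k)\leq\tfrac53|\Gamma_m-\Gamma_k|+4\|\lambda_ku_k^-\|_*\,\Gamma_m^{1/2},
\]
which tends to zero by Lemma \ref{lem.bounds}.
\end{proof}

\subsection{Forward and backward martingales}

We now look at the process at integer times. Set $P:=P_1$ and $A:=I-P$.

\begin{lemma}\label{lem.ergodic}
The operator $P$ is ergodic.
\end{lemma}

\begin{proof}
For $g\in\Dom(L)$, (H2) gives
\begin{equation}\label{eq.dissipation}
2\int_0^1\!\!\int\gamma\,\big((P_sg)^-\big)^2\,\dif\pi\,\dif s\leq\|g\|^2-\|Pg\|^2,
\end{equation}
and this extends to $L^2(\pi)$ by density. If $Pg=g$, then $P_sg$ is even and has the same norm as $g$ for all $s\in[0,1]$. By (H1), $\langle P_{2s}g,g\rangle=\langle P_sg,JP_sJg\rangle=\|g\|^2$. So $P_{2s}g=g$, and $g$ is constant.
\end{proof}

An \emph{increment} is a real functional $\xi$ of $(Y_s)_{0\leq s\leq1}$. We write $\xi_n$ for the same functional of $(Y_{n+s})_{0\leq s\leq1}$. Under $\bbP$, the sequence $(\xi_n)$ is stationary and ergodic. Two examples are
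\[
\delta g:=g(Y_1)-g(Y_0),\qquad\mcI g:=\int_0^1g(Y_s)\,\dif s .
\]
A square integrable increment is \emph{forward} if $\bbE[\xi|Y_0]=0$, and \emph{backward} if $\bbE[\xi|Y_1]=0$. By the Markov property, the partial sums of a forward increment form a martingale, under $\bbP$ and under $\bbP_y$ for almost every $y$. The sums of a backward increment $Z$, read from right to left, form a martingale under $\bbP$ only. Doob's inequality gives
\begin{equation}\label{eq.doob}
\bbE\max_{k\leq N}\Big|\sum_{n<k}Z_n\Big|^2\leq16N\|Z\|^2 .
\end{equation}

\begin{lemma}\label{lem.odd}
If $h$ is odd and $\|h\|_*<\infty$, then $\mcI h=V+Z$, where $V$ is forward, $Z$ is backward, and $\|V\|,\|Z\|\leq2\|h\|_*$.
\end{lemma}

\begin{proof}
For $g\in L^2(\pi)$, the increment $Z^g=g(Y_0)-P^*g(Y_1)$ is backward, and $\|Z^g\|^2=\|g\|^2-\|P^*g\|^2$. By (H1), inequality \eqref{eq.dissipation} also holds for the adjoint semigroup. Hence
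\[
\big|\bbE[g(Y_0)\,\mcI h]\big|=\Big|\int_0^1\langle(P_s^*g)^-,h\rangle\,\dif s\Big|\leq\|h\|_*\|Z^g\| .
\]
The Riesz theorem provides a backward $Z$ with $\|Z\|\leq\|h\|_*$ and $\bbE[g(Y_0)\mcI h]=\bbE[Z^gZ]=\bbE[g(Y_0)Z]$ for all $g$. So $V=\mcI h-Z$ is forward.
\end{proof}

\begin{proposition}\label{prop.decomposition}
Set $\xi:=\mcI f$, $\bar f(y):=\bbE_y[\xi]$ and $r_m:=\bar f-Au_m$. The following properties hold, where $V$ always denotes a forward increment and $Z$ a backward one.
\begin{itemize}
\item[(C1)] $\sum_m\big(4^{-m}\|u_m\|^2+4^m\|r_m\|^2\big)<\infty$.
\item[(C2)] There is a decomposition $\xi=V+Z+\delta g$ with $g\in L^2(\pi)$.
\item[(C3)] There is a forward increment $D$ such that, for every $\eps>0$, one can write $\xi=D+V+Z+\delta g$ with $\|V\|,\|Z\|\leq\eps$ and $g\in L^1(\pi)$.
\end{itemize}
Moreover, $\|D\|^2=2\lim_m\mcE(u_m)$ and $\|S_n-\sum_{i<n}D_i\|=o(\sqrt n)$.
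\end{proposition}

\begin{proof}
We have $r_m=\lambda_m\int_0^1P_su_m\,\dif s$, so (C1) follows from Proposition \ref{prop.square}.

Set $u_m^*=R_{\lambda_m}^*f=\kappa(u_m^+-u_m^-)$ and
\[
D^m:=\xi+\delta u_m-\lambda_m\mcI u_m,\qquad\hat D^m:=\xi-\delta u_m^*-\lambda_m\mcI u_m^* .
\]
These are the increments of the Dynkin martingales of $u_m$ for $Y$, and of $u_m^*$ for its time reversal. So $D^m$ is forward, $\hat D^m$ is backward, and
\[
\|D^m\|^2=2\mcE(u_m),\qquad\|D^m-D^k\|^2=\|\hat D^m-\hat D^k\|^2=2\mcE(u_m-u_k).
\]
By Proposition \ref{prop.square}, they converge in $L^2$ to a forward $D$ and a backward $\hat D$. By (H2), $u_m^-$ converges in $L^2(\gamma\pi)$ to some function $w$. The convergence holds in $L^1(\pi)$ since $1/\gamma$ is integrable, and in $L^2(\pi)$ in case (a).

For either value of $\kappa$, the definitions give
\begin{align*}
\tfrac12(D^m+\kappa\hat D^m)&=\tfrac{1+\kappa}2\,\xi+\delta u_m^--\lambda_m\mcI u_m^+,\\
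\tfrac12(D^m-\kappa\hat D^m)&=\tfrac{1-\kappa}2\,\xi+\delta u_m^+-\lambda_m\mcI u_m^- .
\end{align*}
Since $\|\lambda_mu_m\|\to0$, the first line converges to
\begin{equation}\label{eq.limit}
\tfrac12(D+\kappa\hat D)=\tfrac{1+\kappa}2\,\xi+\delta w .
\end{equation}
If $\kappa=1$, we are in case (a), and \eqref{eq.limit} is (C2). If $\kappa=-1$, then (C2) is Lemma \ref{lem.odd} for $h=f$. Adding \eqref{eq.limit} to the second line, we get
\[
\xi=D+\tfrac12(D^m-D)-\tfrac\kappa2(\hat D^m-\hat D)+\mcI(\lambda_mu_m^-)-\delta(u_m^++w).
\]
By Lemmas \ref{lem.bounds} and \ref{lem.odd}, this proves (C3) upon taking $m$ large.

Finally, for $4^{m-1}<n\leq4^m$, the definition of $D^m$ gives $\|S_n-\sum_{i<n}D_i\|\leq\sqrt n\|D^m-D\|+3\|u_m\|$, which is $o(\sqrt n)$.
\end{proof}

\section{Proof of the main result}\label{SectionProof}

In Sections \ref{SubsectionTightness} and \ref{SubsectionLimit} we use only the ergodicity of $P$ and properties (C1)--(C3). We often use the following remark: if $\zeta_m\geq0$ and $\sum_m\bbE[\zeta_m]<\infty$, then for almost every $y$ we have $\bbE_y[\zeta_m]\to0$, and $\zeta_m\to0$ almost surely under $\bbP_y$. Relations between functions on $E$ hold $\pi$-almost everywhere. This is harmless, since from almost every starting point the chain avoids a given null set.

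\medskip

\textbf{Notations.} Fix any decomposition $\xi=V+Z+\delta g$ with $V$ forward, $Z$ backward and $g\in L^1(\pi)$. Define the rescaled correctors
\[
\chi_m:=2^{-m}(u_m+g).
\]
Since $\bbE_y[Z]=\bar f(y)+Ag(y)$, the increment $W^m:=\delta(u_m+g)+Z-r_m(Y_0)$ is forward. Its definition can be rewritten as
\begin{equation}\label{eq.step}
\chi_m(Y_1)+2^{-m}Z=\chi_m(Y_0)+2^{-m}\big(W^m+r_m(Y_0)\big).
\end{equation}
Put $\beta_m=(1+4^{-m})^{-1}$, and call $H\geq0$ \emph{$m$-excessive} if $\beta_mPH\leq H$. Then $\beta_m^nH(Y_n)$ is a supermartingale, so that
\begin{equation}\label{eq.excessive}
\bbE_y[H(Y_\tau)]\leq3H(y)
\end{equation}
for every integer-valued stopping time $\tau\leq4^m$.

\subsection{Tightness of the correctors}\label{SubsectionTightness}

We first control all the scales above $m$ by a single excessive function.

\begin{lemma}\label{lem.theta}
There are $m$-excessive functions $\Theta_m\in L^2(\pi)$, tending to $0$ almost everywhere, such that
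\begin{equation}\label{eq.tail}
\Big(\sum_{l\geq m}\chi_l^2\Big)^{1/2}\leq2|\chi_m|+2\Theta_m .
\end{equation}
\end{lemma}

\begin{proof}
Let $U_j=u_j-u_{j-1}$, so that $AU_j=r_{j-1}-r_j$. The operator $G_j=(I+4^jA)^{-1}=(1-\beta_j)\sum_n\beta_j^nP^n$ is Markov and preserves $\pi$. By Jensen's inequality,
\[
4^{-j}U_j^2\leq q_j:=4^{-j}G_j\big[(U_j+4^jAU_j)^2\big].
\]
The function $q_j$ is $j$-excessive, hence $m$-excessive for $m\leq j$, and $\sum_j\int q_j\,\dif\pi<\infty$ by (C1). Take $\Theta_m=(\sum_{j>m}q_j)^{1/2}$. It is $m$-excessive by Jensen's inequality again, and \eqref{eq.tail} follows from \eqref{eq.hardy}.
\end{proof}

\begin{proposition}\label{prop.corrector}
For almost every $y$,
\[
\sup_{\tau\leq4^m}\bbE_y\big[(|\chi_m|+\Theta_m)(Y_\tau)\big]\longrightarrow0,
\]
where the supremum is over integer-valued stopping times. In particular, $\max_{n\leq4^m}(|\chi_m|+\Theta_m)(Y_n)$ tends to $0$ in $\bbP_y$-probability.
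\end{proposition}

\begin{proof}
\emph{An excessive barrier.} Fix $\eta\in(0,1)$, and iterate the map
\[
h\longmapsto\max\big(|\chi_m|-\eta-\Theta_m,\ \beta_mPh\big)
\]
starting from $0$. The iterates increase, and they are bounded by the integrable function $\sum_n\beta_m^nP^n|\chi_m|$. Their limit $h_m\geq0$ is a fixed point. Set
\[
H_m:=\eta+\Theta_m+h_m,\qquad\theta_m:=\chi_m/H_m,\qquad\nu_m:=h_m-\beta_mPh_m\geq0 .
\]
Then $H_m$ is $m$-excessive, $|\theta_m|\leq1$, and $\nu_m$ vanishes unless $|\theta_m|=1$. Moreover
\begin{equation}\label{eq.charge}
AH_m\geq\nu_m-4^{-m}H_m,\qquad\int\nu_m\,\dif\pi=\beta_m4^{-m}\int h_m\,\dif\pi .
\end{equation}
We claim that
\begin{equation}\label{eq.claim}
\sum_m\int h_m\,\dif\pi<\infty .
\end{equation}
This implies that $H_m\to\eta$ almost everywhere. Since $|\chi_m|+\Theta_m\leq2H_m$, the first assertion then follows from \eqref{eq.excessive} by letting $\eta\to0$ along a sequence. The second follows by stopping at the first passage above a level.

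\medskip

\emph{A convexity inequality.} Let $\varphi$ be the even $\mathcal C^1$ function that vanishes on $[-\frac12,\frac12]$ and has $\varphi''=\Ind_{1/2<|s|<1}$. Then $|\varphi'|\leq\frac12$. The function $\psi(s)=s\varphi'(s)-\varphi(s)$ takes values in $[0,\frac38]$, vanishes on $[-\frac12,\frac12]$, and equals $\frac38$ at $\pm1$. The function
\[
\Phi(c,H):=H\varphi(c/H)
\]
is convex on $\bbR\times(0,\infty)$, with gradient $(\varphi'(c/H),-\psi(c/H))$, and $0\leq\Phi\leq|c|/2$.

Drop the index $m$ from $\chi,H,\theta$, and put $z=2^{-m}Z$. By \eqref{eq.step} and convexity,
\begin{align*}
\Phi\big(\chi(Y_1)+z,H(Y_1)\big)\geq{}&\Phi(\chi,H)(Y_0)+2^{-m}\varphi'(\theta(Y_0))\big(W^m+r_m(Y_0)\big)\\
&-\psi(\theta(Y_0))\big(H(Y_1)-H(Y_0)\big).
\end{align*}
In the other direction, Taylor's formula in the first variable gives
\[
\Phi\big(\chi(Y_1)+z,H(Y_1)\big)\leq\Phi(\chi,H)(Y_1)+\varphi'(\theta(Y_1))\,z+\mathcal R_m,
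\]
with
\[
\mathcal R_m:=z^2\,\frac{\Ind_{|\theta|>1/4}}H(Y_1)+|z|\Ind_{|z|>\eta/4}.
\]
Indeed, if $|z|\leq H(Y_1)/4$, the remainder is at most $z^2/H(Y_1)$, and it vanishes when $|\theta(Y_1)|\leq\frac14$. Otherwise $|z|>\eta/4$, and the remainder is at most $|z|$.

Take expectations under $\bbP$. The terms $\Phi(\chi,H)$ cancel by stationarity. The terms linear in $W^m$ and $z$ vanish, because $W^m$ is forward and $Z$ is backward. We are left with
\[
\int\psi(\theta)\,AH\,\dif\pi\leq2^{-m}\int|\varphi'(\theta)||r_m|\,\dif\pi+\bbE[\mathcal R_m].
\]
Now $\psi(\theta)\nu_m=\frac38\nu_m$. Where $\psi(\theta)$ or $\varphi'(\theta)$ is non-zero, we have $H\leq2|\chi|$ and $|\chi|>\eta/2$. So \eqref{eq.charge} yields, for a numerical constant $C$,
\begin{equation}\label{eq.mass}
\frac1C\int h_m\,\dif\pi\leq\int\big(|\chi_m|+2^m|r_m|\big)\Ind_{|\chi_m|>\eta/2}\,\dif\pi+4^m\,\bbE[\mathcal R_m].
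\end{equation}

\medskip

\emph{Summation over the scales.} Distinguishing according to which of $|u_m|$ and $|g|$ is larger, we find
\[
|\chi_m|\Ind_{|\chi_m|>\eta/2}\leq8\eta^{-1}4^{-m}u_m^2+2^{1-m}|g|.
\]
We also have
\[
2^m|r_m|\Ind_{|\chi_m|>\eta/2}\leq4^mr_m^2+2\eta^{-1}|\chi_m|\Ind_{|\chi_m|>\eta/2}.
\]
By (C1), the integral on the right of \eqref{eq.mass} is therefore summable in $m$. Next, for any $\alpha>0$,
\begin{equation}\label{eq.jumps}
\sum_m2^m|Z|\Ind_{|Z|>2^m\alpha}\leq2Z^2/\alpha,
\end{equation}
which takes care of the second part of $\mathcal R_m$.

For the first part, it is enough to show that $\sum_mH_m^{-1}\Ind_{|\theta_m|>1/4}$ is a bounded function. Fix a point. For $i\geq0$, let $I_i$ be the set of those $m$ for which $|\theta_m|>\frac14$ and $2^i\eta\leq H_m<2^{i+1}\eta$. If $I_i$ is not empty, \eqref{eq.tail} at its smallest element gives $\sum_{l\in I_i}\chi_l^2\leq64(2^i\eta)^2$. Each term of this sum exceeds $(2^i\eta)^2/16$, so $I_i$ has at most $2^{10}$ elements. The series is thus at most $2^{11}/\eta$, and \eqref{eq.claim} is proved.
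\end{proof}

\subsection{Brownian limit}\label{SubsectionLimit}

We can now recover, from a fixed starting point, a form of Doob's inequality for the backward martingale.

\begin{proposition}\label{prop.backward}
There is a numerical constant $C$ such that, for almost every $y$ and all $\alpha>0$,
\[
\limsup_{m\to\infty}\bbP_y\Big(\max_{k\leq4^m}\Big|\sum_{n<k}Z_n\Big|>2^m\alpha\Big)\leq\frac{C\|Z\|}\alpha .
\]
\end{proposition}

\begin{proof}
Put $N=4^m$ and
\[
c_n=\chi_m(Y_n),\qquad z_n=2^{-m}Z_n,\qquad w_n=2^{-m}W^m_n,\qquad s_n=2^{-m}r_m(Y_n),
\]
so that \eqref{eq.step} reads $c_{n+1}+z_n=c_n+w_n+s_n$. Squaring and summing, we get
\begin{equation}\label{eq.energy}
\sum_{n<k}(w_n+s_n)^2=\sum_{n<k}z_n^2+2\sum_{n<k}c_{n+1}z_n-2\sum_{n<k}c_n(w_n+s_n)+c_k^2-c_0^2 .
\end{equation}

\emph{Negligible terms.} The following statements hold for almost every $y$. By the ergodic theorem, $\sum_{n<N}z_n^2\to\|Z\|^2$ almost surely. The variable $\varsigma=\sum_{n<N}|s_n|$ has $\bbE[\varsigma^2]\leq4^m\|r_m\|^2$, so $\bbE_y[\varsigma]\to0$ by (C1). For any $\alpha>0$, \eqref{eq.jumps} shows that $\bbE_y\sum_{n<N}|z_n|\Ind_{|z_n|>\alpha}\to0$, and so $\bbE_y\max_{n<N}|z_n|\to0$.

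The main term is the second sum on the right of \eqref{eq.energy}. Let $\tilde\chi_m=\chi_m\Ind_{|\chi_m|+\Theta_m\leq1}$. Applying \eqref{eq.tail} at the first $m$ for which the indicator is non-zero, we see that $\sum_m\tilde\chi_m^2\leq4$. The increment $\tilde\chi_m(Y_1)Z$ is backward, so by \eqref{eq.doob},
\[
\sum_m\bbE\max_{k\leq4^m}\Big|\sum_{n<k}\tilde\chi_m(Y_{n+1})z_n\Big|^2\leq16\sum_m\bbE\big[\tilde\chi_m(Y_1)^2Z^2\big]\leq64\|Z\|^2 .
\]
By Proposition \ref{prop.corrector}, $\tilde\chi_m(Y_n)=c_n$ for all $n\leq N$ with $\bbP_y$-probability tending to one. Hence
\[
\max_{k\leq N}\Big|\sum_{n<k}c_{n+1}z_n\Big|\longrightarrow0\quad\text{in $\bbP_y$-probability.}
\]

\emph{The forward martingale.} Fix $K>\|Z\|$ and $\eta\in(0,1)$. Let $\tau$ be the minimum of $N$ and of the first $k$ such that $\sum_{n<k}w_n^2>K^2$ or $|c_k|>\eta$. If $\tau\geq1$, then
\[
|w_{\tau-1}|\leq|c_\tau|+\eta+\max_{n<N}|z_n|+\varsigma .
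\]
Since $\bbE_y|c_\tau|\to0$ by Proposition \ref{prop.corrector}, we obtain $\limsup\bbE_y(\sum_{n<\tau}w_n^2)^{1/2}\leq K+\eta$. Davis' inequality, which bounds the expected maximum of a martingale by a constant $C$ times the expected square root of its quadratic variation, gives
\begin{equation}\label{eq.davis}
\begin{split}
\limsup\bbE_y\max_{k\leq\tau}\Big|\sum_{n<k}w_n\Big|&\leq C(K+\eta),\\
\limsup\bbE_y\Big|\sum_{n<\tau}c_nw_n\Big|&\leq C\eta(K+\eta).
\end{split}
\end{equation}
By \eqref{eq.energy} at time $\tau$ and the previous step,
\[
\sum_{n<\tau}w_n^2\leq\|Z\|^2+2\Big|\sum_{n<\tau}c_nw_n\Big|+o(1)
\]
in $\bbP_y$-probability. As $\max_{n\leq N}|c_n|\to0$ in probability, Markov's inequality shows that
\[
\limsup\bbP_y(\tau<N)\leq\frac{4C\eta(K+\eta)}{K^2-\|Z\|^2}.
\]
Finally, $|\sum_{n<k}z_n-\sum_{n<k}w_n|\leq\varsigma+|c_0|+|c_k|$. So the upper limit in the statement is at most
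\[
\frac{2C(K+\eta)}\alpha+\frac{4C\eta(K+\eta)}{K^2-\|Z\|^2}.
\]
Let $\eta\to0$, then $K\downarrow\|Z\|$.
\end{proof}

\begin{proposition}\label{prop.approx}
For almost every $y$,
\[
n^{-1/2}\max_{k\leq n}\Big|\sum_{i<k}(\xi_i-D_i)\Big|\longrightarrow0\quad\text{in $\bbP_y$-probability.}
\]
\end{proposition}

\begin{proof}
It is enough to consider $n=4^m$. Call a sequence of functions $(g_m)$ \emph{negligible} if $2^{-m}\max_{n\leq4^m}|g_m(Y_n)|\to0$ in $\bbP_y$-probability for almost every $y$. A fixed function of $L^2(\pi)$ is negligible, by the Borel--Cantelli lemma. Proposition \ref{prop.corrector}, applied to the decomposition (C2), then shows that $(u_m)$ is negligible.

Now take the decomposition (C3), whose forward part is $D+V$. The same proposition shows that $(u_m+g)$ is negligible, hence so is $g$. We have
\[
\sum_{i<k}(\xi_i-D_i)=\sum_{i<k}V_i+\sum_{i<k}Z_i+g(Y_k)-g(Y_0).
\]
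By the pointwise ergodic theorem for $P$ \cite{Kre}, $n^{-1}\sum_{i<n}\bbE_y[V_i^2]\to\|V\|^2$ for almost every $y$. Doob's inequality for the first sum and Proposition \ref{prop.backward} for the second give
\[
\limsup_m\bbP_y\Big(\max_{k\leq4^m}\Big|\sum_{i<k}(\xi_i-D_i)\Big|>3\cdot2^m\alpha\Big)\leq\frac{\eps^2}{\alpha^2}+\frac{C\eps}\alpha .
\]
We conclude by letting $\eps\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Apply Propositions \ref{prop.decomposition} and \ref{prop.approx} to the even and odd parts of each coordinate of $f$. We obtain a forward increment $D$ with values in $\bbR^d$, and $t^{-1}\bbE[S_t\otimes S_t]\to\Sigma:=\bbE[D\otimes D]$. For almost every $y$, the ergodic theorem gives, $\bbP_y$-almost surely,
\[
\frac1n\sum_{i<n}\bbE_{Y_i}[D\otimes D]\to\Sigma,\qquad\frac1n\sum_{i<n}\bbE_{Y_i}\big[|D|^2\Ind_{|D|>\alpha\sqrt n}\big]\to0\quad\text{for all }\alpha>0.
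\]
These are the hypotheses of the martingale invariance principle \cite[Theorem VIII.3.33]{JS}, so the sums of $D$ converge under $\bbP_y$ to the announced Brownian motion. Proposition \ref{prop.approx} transfers the convergence to $S$ at integer times. The other times do not matter, because $\max_{i\leq n}\int_i^{i+1}|f(Y_s)|\dif s=o(\sqrt n)$ almost surely.
\end{proof}

\subsection{From kinetic processes to random media}\label{SubsectionMedia}

We now prove Theorem \ref{thm.media}. Let $(\Omega,\mathbf P)$ be the space of media, with its translations $\tau_x$. The three models have a common form. The velocity lives in a manifold $\mathcal V$ carrying an even probability $\mu$, and the generator in the medium $\omega$ is
\[
L^\omega=\mcB+\dive_\mu(a\nabla_v).
\]
The vector field $\mcB$ preserves the measure $\mathsf m=\rho(x)\,\dif x\,\mu(\dif v)$ and changes sign under $J:v\mapsto-v$. Its $x$-component $b(x,v)$ is an invertible linear function of $v$. The data are as follows.
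\begin{itemize}
\item[(i)] $\mathcal V=\mathbb S^{d-1}$, $\mcB=v\cdot\nabla_x$, $\rho=1$ and $a=\frac12\sigma^2\Pi_{v^\perp}\mathsf C\,\Pi_{v^\perp}$. The measure $\mu$ has density proportional to $(v\cdot\mathsf C^{-1}v)^{(1-d)/2}$. It is symmetrising for the velocity, which for constant $\sigma$ is the projection of the reversible diffusion of \cite[Section 2.1]{Per}.
\item[(ii)] $\mathcal V=\mathbb S^{d-1}$ with its uniform measure, $b=\mathsf g^{-1/2}v$, $\mcB$ is the geodesic vector field, $\rho=\sqrt{\det\mathsf g}$, and $a$ is a constant multiple of the identity.
\item[(iii)] $\mathcal V=\bbR^d$ with the standard Gaussian measure, $\mcB=v\cdot\nabla_x-\nabla U\cdot\nabla_v$ and $\rho=e^{-U}$.
\end{itemize}
The vertical vector fields, together with their iterated brackets with $\mcB$, span the tangent space. So $L^\omega$ and $\partial_t-L^\omega$ are hypoelliptic \cite{Hor}, and the transition laws are absolutely continuous. We set
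\[
E=\Omega\times\mathcal V,\qquad\pi=\frac{\rho}{\bfE[\rho]}\,\mathbf P\otimes\mu,\qquad Y_t=(\tau_{x_t}\omega,v_t).
\]
Then $x_t-x_0=\int_0^tb(Y_s)\dif s$, and $b$ is odd.

\medskip

\emph{Time reversal and lifetime.} The formal adjoint of $L^\omega$ with respect to $\mathsf m$ is $JL^\omega J$. If the coefficients do not depend on $x$ outside a compact set, it is classical that the law of the path on $[0,T]$, started from $\mathsf m$, is then invariant under time reversal composed with $J$. A path whose position stays in a compact set does not see the coefficients elsewhere. Moreover, the process can only explode if its position leaves every compact set. So for general coefficients, the same invariance holds on the event of survival up to time $T$.

Averaging over the medium, we get (H1) for the possibly killed semigroup of $Y$. In particular $\pi$ is subinvariant, so the mean length of the path of $x$ before time $T$ and before explosion is at most $T\|b\|_{L^1(\pi)}<\infty$. There is thus no explosion under $\bbP$, and $\pi$ is invariant. The semigroup is strongly continuous, because bounded functions that are smooth along the orbits of the translations, and in $v$, are dense in $L^2(\pi)$.

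\medskip

\emph{Damping and ergodicity.} The functions $g=R_1h$, with $h$ bounded and smooth in the above sense, form a core for $L$. They are smooth by hypoellipticity, and It\^o's formula for the bracket of their Dynkin martingale gives
\begin{equation}\label{eq.carre}
\mcE(g)=\int a\nabla_vg\cdot\nabla_vg\,\dif\pi .
\end{equation}
By closure, \eqref{eq.carre} holds on $\Dom(L)$, and $Lg=L^\omega g$ in the sense of distributions for almost every $\omega$. Let $\gamma(\omega)$ be the spectral gap of $\mu$, times the infimum over $v$ of the least eigenvalue of $a$ at $x=0$. The Poincar\'e inequality for $\mu$ gives
\begin{equation}\label{eq.fibre}
\int\gamma\,(g^-)^2\dif\pi\leq\int\gamma\Big(g-\int g\,\dif\mu\Big)^2\dif\pi\leq\mcE(g),
\end{equation}
which contains (H2). If $Lg=0$, then $g$ does not depend on $v$, by \eqref{eq.fibre}. Then $b\cdot\nabla_xg=0$ for all $v$, so $g$ is translation invariant, hence constant. Thus $Y$ is ergodic and kinetic.

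\medskip

\emph{Convergence.} Theorem \ref{thm.main}(b) applies to $f=b$. We take $(p,q)=(\infty,1)$ in case (i) and $(p,q)=(1,\infty)$ in case (ii). In case (iii) we take the given $q>1$, since $b$ has moments of all orders. By stationarity, for almost every medium, the process does not explode and the invariance principle holds from $\mathsf m$-almost every initial condition. From an arbitrary initial condition, the process survives for a short time with probability close to one, and its law at that time is absolutely continuous. By the Markov property, both conclusions extend to all initial conditions.

\medskip

\emph{Non-degeneracy.} Fix a unit vector $e$, and let $u_m$ be associated with $f=e\cdot b$. Set
\[
h:=\rho^{-1}\,b\cdot\Big(\int b\otimes b\,\dif\mu\Big)^{-1}e .
\]
Then $\rho\int bh\,\dif\mu=e$, so that $\int\mcB h\,\dif\mu=\rho^{-1}\dive_xe=0$ and $\langle f,h\rangle=1/\bfE[\rho]$. Under the stated assumptions, $h$, $bh$, $a^{1/2}\nabla_vh$, $\mcB h$ and $\gamma^{-1/2}\mcB h$ are in $L^2(\pi)$; note that $\mcB h=0$ in case (i).

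Test the equation $(\lambda_m-L^\omega)u_m=f$ against $\zeta(x)h$, where $\zeta$ is a smooth bump function of integral one, and average over the medium. In case (iii) we insert a cut-off in $v$, which can be removed since $h$ is linear in $v$. The term containing $\nabla\zeta$ vanishes by stationarity, and we get
\[
\frac1{\bfE[\rho]}=\lambda_m\langle u_m,h\rangle+\int a\nabla_vu_m\cdot\nabla_vh\,\dif\pi+\langle u_m,\mcB h\rangle .
\]
The first term on the right tends to zero. The other two are $O(\mcE(u_m)^{1/2})$, by \eqref{eq.carre}, \eqref{eq.fibre} and $\int\mcB h\,\dif\mu=0$. Hence $e\cdot\Sigma e=2\lim\mcE(u_m)>0$. This completes the proof of Theorem \ref{thm.media}.\qed

\section{Going further}\label{SectionFurther}

\subsection{A theorem for general Markov chains}

The flip $J$ played no role in Sections \ref{SubsectionTightness} and \ref{SubsectionLimit}. Those sections therefore prove the following statement.

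\begin{theorem}\label{thm.general}
Let $(Y_n)$ be any stationary ergodic Markov chain, and $\xi$ a square integrable function of $(Y_0,Y_1)$ satisfying (C2) and (C3). Set $S_n=\sum_{i<n}\xi_i$ and $m_n(y)=\bbE_y[S_n]$, and assume that
\begin{equation}\label{eq.l2}
\sum_{n\geq1}n^{-2}\|m_n\|^2<\infty .
\end{equation}
Then $S$ satisfies the invariance principle with variance $\|D\|^2$ under $\bbP_y$, for almost every $y$.
\end{theorem}

\begin{proof}
We only need to find functions $u_m$ satisfying (C1). For $N=4^m$, take $u_m=N^{-1}\sum_{N<n\leq2N}m_n$. Then $r_m=N^{-1}P^{N+1}m_N$. The identity $m_{N+n}=m_N+P^Nm_n$ gives $\|m_N\|\leq\|m_n\|+\|m_{N+n}\|$ for every $n$. So $4^{-m}\|u_m\|^2$ and $4^m\|r_m\|^2$ are both bounded by a constant times $\sum_{N<n\leq3N}n^{-2}\|m_n\|^2$.
\end{proof}

Conditions (C2) and (C3) are a form of the approximation in $H_{-1}$ by which the central limit theorem is usually proved at equilibrium \cite{Var,KLO}. Given them, the condition $\sum n^{-3/2}\|m_n\|<\infty$ of \cite{MW,CM} can thus be replaced by its $\ell^2$ version \eqref{eq.l2}.

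All our convergences are in the uniform topology. We do not study the rough path lift, which is what \cite{Per} uses to develop the motion on a fixed manifold. The mixing velocities allowed in \cite{Per} need not satisfy (H1), so neither result contains the other.

\subsection{Examples}\label{SubsectionExamples}

\subsubsection{Hamiltonian flows with refreshment}
Let $\pi$ be the product of a law for the position and an even law for the velocity. Take any $\pi$-preserving flow that is reversed by $v\mapsto-v$, and resample the velocity at a constant rate $\gamma>0$. If $\Pi$ denotes the average over the velocity, the generator is the sum of a skew-adjoint operator and of $\gamma(\Pi-I)$. So (H1) holds, and $\mcE(g)=\gamma\|g-\Pi g\|^2\geq\gamma\|g^-\|^2$. Theorem \ref{thm.main} applies as soon as the process is ergodic, however small $\gamma$ is.

This covers billiards among stationary random scatterers with an arbitrarily weak velocity noise. It also covers randomised Hamiltonian Monte Carlo, for which (H1) is the skew detailed balance condition of \cite{AL}. For this sampler, finite asymptotic variance implies the functional central limit theorem, with no assumption on the tails of the target.

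\subsubsection{Layered heat baths}
The exponent in Theorem \ref{thm.media}(i) cannot be lowered. Cut the first coordinate axis into intervals by a stationary renewal process, in such a way that intervals of length $4R_k$ cover a fraction of the line proportional to $2^{-k}$, for $k\geq1$. On the corresponding layers set $\sigma^2=2^{-k}/k$, and make $\sigma$ smooth by increasing it near the interfaces. Then $\bfE[\sigma^{-2q}]<\infty$ for all $q<1$.

With probability of order $2^{-k}$, the particle sees a constant $\sigma$ up to time $R_k$. For constant $\sigma$ and large $t$, the variance at time $t$ is of order $t\sigma^{-2}$. So if $R_k$ grows fast enough, $R_k^{-1}\bbE|x_{R_k}|^2\geq ck$ for some $c>0$, and the variance is not $O(t)$.

\subsubsection{Undamped oscillators}
Hypothesis (H2) cannot be dropped, even at equilibrium. Couple a velocity to a bath of oscillators, in the spirit of \cite{FKM}:
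\[
\dif v=\Big(-v+\sum_kc_ky_k\Big)\dif t+\sqrt2\,\dif B,\qquad\dif y_k=(-c_kv+\omega_kz_k)\dif t,\qquad\dif z_k=-\omega_ky_k\dif t,
\]
with $\omega_k=c_k^2=2^{-k^2}$. The standard Gaussian product measure is invariant, and (H1) holds for the flip of $v$ and of all the $z_k$.

An eigenvector of the drift with a purely imaginary eigenvalue would have $v=0$. It would then be supported on one oscillator, which the first equation forbids. This Gaussian process therefore has no atom in its spectrum, and it is ergodic. Take $f=v$. Gaussian integration by parts gives $\langle v,g\rangle^2\leq\mcE(g)$, so $\bbE[S_t^2]=O(t)$, as in Lemma \ref{lem.odd}. However, solving the resolvent equation among linear functions, we find
\[
\langle v,R_\lambda v\rangle=\Big(1+\lambda+\sum_k\frac{c_k^2\lambda}{\lambda^2+\omega_k^2}\Big)^{-1}.
\]
This tends to $\frac23$ along $\lambda=\omega_k$, and to $1$ along $\lambda=\sqrt{\omega_k\omega_{k+1}}$. Hence $t^{-1}\bbE[S_t^2]$ has no limit, and the centred Gaussian variable $t^{-1/2}S_t$ does not converge in law.

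\end{document}
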